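\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\numberwithin{thm}{section}
\numberwithin{lem}{section}
\numberwithin{rmk}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{\mathsf H}

\title{The sharp lifespan in the Hou-Luo scenario with weak buoyancy or swirl}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The 2D Boussinesq system with constant density and the 3D axi-symmetric Euler
equation without swirl, away from the axis, are globally regular. It is known
that a density or swirl of size $\ep$ cannot produce a singularity before a
time of order $\log\log(1/\ep)$. We prove that in the presence of a boundary
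this bound is attained, and we find the exact constant. For vorticity bounded
by one and $C^{1,\alpha}$ data with small $\alpha$, the shortest lifespan is
\[
 \frac{\pi}{2}\log\log\frac1\ep+O(1).
\]
The extremal solutions have the geometry of the Hou-Luo scenario. They follow
the double exponential compression of Kiselev and \v Sver\'ak for almost all
of their life, and then blow up at the hyperbolic point on the boundary. The
equations are not simplified and no computer assistance is used. The main new
tool is a monotonicity inequality that controls the shear near the boundary
all the way to the singular time.
\end{abstract}
\maketitle

\section{Introduction}

Two extreme phenomena in ideal fluids take place at a hyperbolic stagnation
point on a rigid wall. One is the singularity found numerically by Luo and Hou
\cite{LH} in 3D axi-symmetric Euler flow with swirl. The other is the double
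exponential growth of the vorticity gradient in 2D Euler flow, proved by
Kiselev and \v Sver\'ak \cite{KS} in the same geometry. He and Kiselev
\cite{HK} describe two obstacles to passing from the second to the first. Once
swirl or buoyancy is present, the vorticity is unbounded, and the error terms
in the velocity formula of \cite{KS} can compete with its main term. In
addition, shear near the wall can thin the vorticity and deplete the
nonlinearity. They study these effects in two models. In this paper we carry
out the passage for the full equations, in H\"older classes, and use it to
determine how soon a weak swirl or buoyancy can create a singularity.

We treat two equations at once. In the periodic channel
$\Pi=(\R/2\pi\mathbb Z)\times(0,\frac12)$, consider
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\pa_t\omega+u\cdot\na\omega=g\,\pa_1\rho,\qquad \pa_t\rho+u\cdot\na\rho=0,\\
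&u=h^{-1}\na^\perp\psi,\qquad
-\operatorname{div}(h^{-1}\na\psi)=h\omega,\qquad \psi|_{\pa\Pi}=0,
\end{aligned}\right.
\end{equation}
where $\na^\perp=(-\pa_2,\pa_1)$. For $h=g=1$ this is the inviscid Boussinesq
system. For $h=1-x_2$ and $g=h^{-4}$ it is the axi-symmetric Euler equation
between the cylinders $r=\frac12$ and $r=1$, with zero axial flux. In that case
$z=x_1$, $r=1-x_2$, $\omega=\omega^\theta/r$ and $\rho=(ru^\theta)^2$. All
results below hold in both cases.

Let $0<\alpha<1$. For $\omega_0,\na\rho_0\in C^\alpha$, the system has a unique
local solution in this class, and it continues as long as
$\|\na\rho\|_\infty$ stays bounded. See \cite{CKN} for the plane; the standard
proof, by Schauder estimates and the logarithmic bound on $\na u$, applies in
$\Pi$. We write $T_*(\omega_0,\rho_0)$ for the maximal time of existence.

Much is now known about whether $T_*$ can be finite. Elgindi \cite{E} found
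$C^{1,\alpha}$ singularities for the Euler equation, using $\alpha$ as a small
parameter. Chen and Hou proved blow up at a wall, first for $C^{1,\alpha}$ data
with small $\alpha$ \cite{CH1}, and then for smooth data with computer
assistance \cite{CH2}. Layered constructions have recently produced
singularities away from boundaries, with forcing \cite{CLM,AB} and without it
\cite{O,Axi}.

Our concern is the time of blow up near the globally regular case
$\na\rho_0=0$. For a fixed vorticity $\omega_0$, put
\[
 T_\alpha(\omega_0,\ep)=\inf\{T_*(\omega_0,\rho_0):\
 \|\na\rho_0\|_{C^\alpha}\le\ep\}.
\]
Danchin \cite{D} proved lower bounds of order $\log\log(1/\ep)$ for the
lifespan, for the planar Boussinesq system and for axi-symmetric flows with
small swirl. The double logarithm comes from the double exponential estimate
for 2D Euler. To our knowledge, it was not known in any domain whether so short
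a lifespan really occurs. It does not follow by rescaling a known singular
solution: slowing it down by a factor $\sqrt\ep$ gives a lifespan of order
$\ep^{-1/2}$.

We first identify the constant in the lower bound. No symmetry is needed.

\begin{thm}\label{T1}
Let $0<\alpha<1$, $\omega_0\in C^\alpha(\overline\Pi)$ and $|\omega_0|\le1$.
There is $C=C(\alpha,\omega_0)$ such that, for all small $\ep$,
\[
 T_\alpha(\omega_0,\ep)\ge\frac\pi2\log\log\frac1\ep-C .
\]
Up to this time, $\|\na\rho_0\|_{C^\alpha}\le\ep$ implies
$\|\na\rho(t)\|_{C^\alpha}\le\ep^{1/2}$.
\end{thm}

The main result is that this bound is attained up to an additive constant.

\begin{thm}\label{T2}
There are $\omega_0\in C^\infty(\overline\Pi)$ with $\|\omega_0\|_\infty=1$,
and $\alpha_0>0$, such that for every $0<\alpha\le\alpha_0$,
\[
 T_\alpha(\omega_0,\ep)=\frac\pi2\log\log\frac1\ep+O(1)
 \qquad\text{as }\ep\to0 .
\]
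The upper bound is realized by solutions with $\omega$ odd and $\rho\ge0$ even
in $x_1$, for which $\sup_{x_1}|\omega(x_1,0,t)|\to\infty$ as $t\to T_*$.
\end{thm}

\begin{rmk}
1. For the Euler equation, take $\rho_0\geq 0$ as in Theorem \ref{T2}, of size
$\ep^3$, and set $ru_0^\theta=(\ep^2+\rho_0)^{1/2}$. Then
$\|u_0^\theta\|_{C^{1,\alpha}}\lesssim\ep$. Replacing $\ep$ by a fixed power of
itself changes $\log\log(1/\ep)$ by a constant. So there is a global smooth
flow without swirl which a swirl of size $\ep$ destroys at time
$\frac\pi2\log\log\frac1\ep+O(1)$, and no such swirl does so sooner.

2. We write $F\lesssim G$ for $F\le CG$, and $F\approx G$ if also
$G\lesssim F$. Throughout, $\kappa=2/\pi$ and $\HH=\operatorname{diag}(-1,1)$.
\end{rmk}

The restriction to small $\alpha$ is essential to our proof, and we do not
obtain blow up at this time from smooth densities. What we can show for smooth
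data is that the density is amplified at the same time.

\begin{thm}\label{T3}
Let $\omega_0$ be as in Theorem \ref{T2}, let $\rho_0=\ep\cos x_1$, and put
$\tau=\frac\pi2\log\log\frac1\ep$. There is $C$ such that, for small $\ep$,
\[
 \sup_{t\le\tau-C}\|\na\rho(t)\|_\infty\lesssim\ep^{1/2},\qquad
 \sup_{t<\min(T_*,\tau+C)}\|\na\rho(t)\|_\infty\ge\Big(\log\frac1\ep\Big)^{-2}.
\]
\end{thm}

Several ingredients come from earlier work. Theorem \ref{T1} is the argument of
\cite{D} with attention to one constant. The invariant region in Section
\ref{S2} is a variant of that in \cite{KS}. The optimal rate $2/\pi$ for 2D
Euler flow in the half-plane is due to Zlato\v s \cite{Z}; we need a version
with two-sided bounds that tolerates a perturbation, and prove it. The role of
small $\alpha$ is taken from \cite{E}, the cusp $|x_1|^{1+\alpha}$ at the wall
from \cite{CH1}, and the Lagrangian variables are close to those of the models
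in \cite{CKY,KT,HK}.

The blow up argument is different from that in \cite{CH1}, which perturbs an
approximate self-similar profile. Our solution starts far from such a profile.
Before it blows up, it is deformed by an external strain by a factor comparable
to a power of $1/\ep$. We use no profile and no linearization. Instead, Lemma
\ref{Lmono} shows that the vorticity accumulated at each scale grows at least
like a fixed power of the compression at that scale. As a consequence, the
error terms in the velocity gradient have time integral $O(\alpha)$ along every
relevant trajectory, even though they become unbounded.

Section \ref{S2} studies the stage in which the density is passive, and proves
Theorems \ref{T1} and \ref{T3}. Section \ref{S3} follows the density into the
singularity and proves Theorem \ref{T2}.

\section{The Euler Stage}\label{S2}

\subsection{The Biot-Savart law and idea of the proof}
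Write $u[\omega]$ for the velocity in \eqref{sys}. Its flow preserves the
measure $h\,dx$. The substitution $\psi=h^{1/2}\varphi$ gives
\begin{equation}\label{phi}
 -\Delta\varphi+V\varphi=h^{3/2}\omega,\qquad
 u=h^{-1/2}\na^\perp\varphi-\tfrac12h'h^{-3/2}\varphi\,e_1 ,
\end{equation}
with $V=0$ or $V=\frac34h^{-2}$. Hence
$\|\varphi\|_{C^{1,1/2}}\lesssim\|\omega\|_{L^4}$. Extend $\varphi$ and
$h^{3/2}\omega$ oddly across the walls, and let $N$ denote convolution with
$-\frac1{2\pi}\log|x|$. If $B$ is a disc of radius $\frac14$ centered in
$\overline\Pi$, then on the concentric disc of radius $\frac16$,
\begin{equation}\label{flat}
 \varphi=N(h^{3/2}\omega\,\mathbf 1_B)+\varphi^r,\qquad
 \|\varphi^r\|_{C^{2,1/2}}\lesssim\|\omega\|_{L^4}.
\end{equation}

Suppose that $\omega$ is bounded and odd in $x_1$. We then work in the quadrant
$x_1,x_2\ge0$, and set
\[
 \Omega(r)=\frac4\pi\int_{y_1,y_2>0,\ r<|y|<1/4}
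 \frac{y_1y_2}{|y|^4}\,\omega(y)\,dy .
\]
The formula of \cite{KS}, in the form we need, says that for $|x|\le\frac18$,
\begin{equation}\label{KS}
 \frac{u_j(x)}{x_j}=(-1)^j\Omega(|x|)
 +O\Big(\|\omega\|_\infty\Big(1+\log\frac{|x|}{x_j}\Big)\Big),\qquad j=1,2.
\end{equation}
To see this, use \eqref{flat}. The vorticity in $|y|>2|x|$ produces the
velocity gradient $\Omega(|x|)\HH+O(\|\omega\|_\infty)$ in the disc of radius
$|x|$. The rest produces a field that is log-Lipschitz at scale $|x|$, and whose
$j$-th component vanishes on $x_j=0$. The corrections due to $h=1+O(x_2)$ and to
$\varphi^r$ are within the stated error.

Here is the plan for Theorem \ref{T2}. We choose $\omega_0$ so that the strain
at the origin is comparable to $e^{\kappa t}$. The fluid there is then
compressed by a factor $D_0(t)$ with $\log D_0\approx e^{\kappa t}$. Inside the
small region around the origin that is free of this vorticity, we place a still
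smaller density cusp of amplitude $A$. Its gradient grows like $AD_0$. We will
show that the solution blows up before $D_0$ reaches $A^{-2}$, and that the
cusp never leaves the vorticity-free region.

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{T1}]
Let $\omega^o$ be $\omega_0$ transported by $u$, and let
$\omega^i=\omega-\omega^o$. Put
\[
 \Lambda(t)=2+\int_0^t\sup_{x,\,|\xi|=1}|\xi\cdot\na u(x,s)\xi|\,ds .
\]
The flow map between any two times in $[0,t]$ has Lipschitz constant at most
$e^{\Lambda(t)}$. Work on the maximal interval on which
$\|\omega^i\|_{C^\alpha}\le1$. There $\omega^i$ contributes $O(1)$ to $\na u$.
By the Schauder estimate at scale $e^{-\Lambda}$, so does the part of $\omega^o$
within distance $e^{-\Lambda}$ of $x$.

For the remaining part use \eqref{phi} and \eqref{flat}. The kernel of
$\xi\cdot\na\na^\perp N\,\xi$ has absolute value
$|\sin2\theta|/(2\pi|x-y|^2)$, where $\theta$ is the angle between $\xi$ and
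$x-y$. Also $h(x)^{-1/2}h(y)^{3/2}\le1+C|x-y|$. Since
$\frac1{2\pi}\int_0^{2\pi}|\sin2\theta|\,d\theta=\kappa$, we obtain
$\Lambda'\le\kappa\Lambda+C$. Thus $\Lambda\lesssim e^{\kappa t}$.

Next, $\|u\|_{C^{1,\alpha}}\lesssim e^\Lambda$. Along trajectories,
$\frac d{dt}\na\rho=-(\na u)^T\na\rho$ and $\frac d{dt}\omega^i=g\pa_1\rho$.
Comparing two trajectories gives
\[
 \|\na\rho\|_{C^\alpha}+\|\omega^i\|_{C^\alpha}
 \lesssim\ep(1+t)^2e^{5\Lambda}\le\ep\exp(Ce^{\kappa t}).
\]
The left side is therefore at most $\ep^{1/2}$ as long as
$e^{\kappa t}\le c\log(1/\ep)$. The continuation criterion completes the proof.
\end{proof}

\subsection{A flow with maximal compression}
Let $b_0$ be a small constant and $a_0=b_0^3$. Let $\omega_0=\omega_0(x_1)$ be
smooth, odd and $2\pi$-periodic. We require that $0\le\omega_0\le1$ on
$[0,\pi]$, that $\omega_0=1$ on $[a_0,\pi-a_0]$, and that $\omega_0=0$ near $0$.

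Consider a solution of \eqref{sys} with this initial vorticity and with
$\rho_0$ even in $x_1$. Split $\omega=\omega^o+\omega^i$ as above, and set
\[
 v=u[\omega^i],\qquad S_0(t)=\pa_2u_2[\omega^o](0,t),\qquad
 D_0(t)=\exp\int_0^tS_0 .
\]
Let $d(t)$ be the distance from the origin to $\operatorname{supp}\omega^o(t)$.

\begin{lem}\label{Louter}
If $b_0$ is small enough, then $S_0\ge4$. Suppose in addition that on $[0,T]$,
\begin{equation}\label{vsmall}
 |v_j|\le x_j\Big(1+\log\frac{|x|}{x_j}\Big),\qquad j=1,2,
\end{equation}
at all points of $\operatorname{supp}\omega^o$ in the quadrant with
$|x|\le\frac18$. Then on $[0,T]$,
\[
 S_0\approx e^{\kappa t},\qquad d\gtrsim D_0^{-2},
\]
and the particle starting at $(a_0,0)$ is within $\exp(-ce^{\kappa t})$ of the
origin. The constants depend only on $\omega_0$.
\end{lem}

\begin{proof}
Let $\Omega$ be formed from $\omega^o$. In the quadrant $0\le\omega^o\le1$, so
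$\Omega$ is nonincreasing and $|r\Omega'(r)|\le\kappa$. By \eqref{KS},
$S_0=\Omega(0)+O(1)$. The part of $\{0<x_1<\pi\}$ where $\omega^o<1$ has area
$O(a_0)$ at all times. Hence
\begin{equation}\label{top}
 \Omega(r)\ge\kappa\log(1/b_0)-C\qquad\text{for }r\le b_0 .
\end{equation}
This proves $S_0\ge4$. Under \eqref{vsmall}, formula \eqref{KS} with this
$\Omega$ holds for the total velocity $u$ on $\operatorname{supp}\omega^o$, with
an absolute constant.

Define $a(t)$, $b(t)$ and $Z=\log(b/a)$ by $a(0)=a_0$, $b(0)=b_0$ and
\[
 \frac{a'}a=-\Omega(a)+C_0\log(2+Z),\qquad \frac{b'}b=-\Omega(b)-C_0,
\]
where $C_0$ is a large absolute constant. We claim that $\omega^o=1$ on
\[
 \mathcal O(t)=\big\{a\le x_1\le b,\quad 0\le x_2\le x_1(1+z)\big\},
 \qquad z=\log(b/x_1).
\]
This is true at $t=0$. While it is true, integration over
$\mathcal O\cap\{x_1\ge s\}$ gives, for $a\le s\le b$,
\begin{equation}\label{filled}
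 \Omega(s)\ge\Omega(b)-C+\kappa\int_0^{\log(b/s)}
 \Big(1-\frac1{1+(1+z)^2}\Big)dz\ge\Omega(b)+\kappa\log\frac bs-C .
\end{equation}
On $\mathcal O$ we have $u_1/x_1=-\Omega(x_1)+O(\log(2+z))$. So for large $C_0$
the fluid leaves $\mathcal O$ strictly through both vertical sides. On the upper
side, $u_2/x_2=\Omega(x_1)+O(\log(2+z))$, and $|z'|\lesssim1+z$ along a
trajectory. By \eqref{filled},
\[
 \frac d{dt}\log\frac{x_2}{x_1(1+z)}\ge2\Omega(b)+2\kappa z-C\log(2+z)-C .
\]
This is positive by \eqref{top} if $b_0$ is small. No particle enters
$\mathcal O$, and the claim persists.

By \eqref{filled}, $Z'\ge\kappa Z-C\log(2+Z)$, and $Z(0)$ is large. So $Z$ grows
exponentially, the function $Z^{-1}\log(2+Z)$ is integrable in time, and
$Z\gtrsim e^{\kappa t}$. Hence $S_0\gtrsim e^{\kappa t}$. The particle starting
at $(a_0,0)$ stays to the left of $a\le e^{-Z}$.

Finally, along any trajectory in $\operatorname{supp}\omega^o$ near the origin,
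\[
 \frac d{dt}\log\frac1{|x|}\le\Omega(|x|)+C
 \le\min\Big(2S_0,\ \kappa\log\frac1{|x|}+C\Big).
\]
This gives $d\gtrsim D_0^{-2}$ and $\log(1/d)\lesssim e^{\kappa t}$. Therefore
$S_0\le\kappa\log(1/d)+C\lesssim e^{\kappa t}$.
\end{proof}

From now on $b_0$ and $\omega_0$ are fixed.

\begin{proof}[Proof of Theorem \ref{T3}]
The first estimate is contained in Theorem \ref{T1}. Let $L=\log(1/\ep)$, and
suppose that $\|\na\rho\|_\infty\le L^{-2}$ for $t<\min(T_*,\tau+C)$. Then the
solution exists up to time $\tau+C$, and
$\|\omega^i\|_\infty\lesssim L^{-2}\log L$. While \eqref{vsmall} holds, Lemma
\ref{Louter} gives $\log(1/d)\le C'L$, with $C'$ depending on $C$. Then
\eqref{KS}, applied to $\omega^i$, improves \eqref{vsmall} for small $\ep$. So
the lemma applies up to time $\tau+C$.

The densities at the origin and at the particle starting from $(a_0,0)$ differ
by $\ep(1-\cos a_0)$. Their distance at time $\tau+C$ is at most
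$\exp(-ce^{\kappa C}L)$, which is below $\ep^2$ if $C$ is large. This
contradicts the assumed bound on $\na\rho$.
\end{proof}

\section{The Buoyant Stage}\label{S3}

\subsection{The Setting}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,\frac12]$,
$\chi=0$ on $[1,\infty)$ and $|\chi'|\le3$. For small $A>0$ let
\begin{equation}\label{data}
 \ell=A^{20},\qquad
 \rho_0(x)=\frac A{1+\alpha}\,|x_1|^{1+\alpha}\chi(|x|/\ell).
\end{equation}
Then $\|\na\rho_0\|_{C^\alpha}\lesssim A$. In the quadrant, with absolute
constants,
\begin{equation}\label{databd}
 |\pa_1\rho_0|\le3Ax_1^\alpha,\qquad |\na\rho_0|\lesssim Ax_1^\alpha,\qquad
 |\na^2\rho_0|\lesssim Ax_1^{\alpha-1}(\alpha+x_1/\ell).
\end{equation}
Let $T_1$ be the supremum of the times $t<T_*$ with $D_0(t)\le A^{-2}$. All
times below are less than $T_1$.

Put $f=h^{3/2}\omega^i$. The strain at radius $r$ is
\[
 S(r,t)=S_0(t)+\frac4\pi\int_{\xi_1,\xi_2>0,\ |\xi|>r}
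 \frac{\xi_1\xi_2}{|\xi|^4}f(\xi,t)\,d\xi .
\]
We label scales by $k\in\R$, and let them move with this strain:
\[
 \pa_t\log R(k,t)=-S(R(k,t),t),\qquad R(k,0)=\ell e^{-k}.
\]
The map $k\mapsto R(k,t)$ is a decreasing $C^1$ diffeomorphism onto
$(0,\infty)$. With $k_+=\max(k,0)$, define
\[
 D(k,t)=\frac{\ell e^{-k}}{R(k,t)},\qquad
 P=A\ell^\alpha e^{-\alpha k_+}D,\qquad
 w=\int_0^tP\,ds,\qquad y=\int_0^tw\,ds .
\]
Here $D$ is the compression at scale $k$. The functions $P$ and $w$ will
approximate $\pa_1\rho$ and $\omega^i$ at that scale, and $y$ is the accumulated
vorticity. Let
\[
 m(k,t)=\frac2\pi\int_0^{\pi/2}f(R\cos\theta,R\sin\theta,t)\sin2\theta\,d\theta,
 \qquad J=-\pa_k\log R=1+\pa_k\log D .
\]
Since $m=-r\pa_rS$ at $r=R$, we have the exact identities
\begin{equation}\label{J}
 \pa_k\big[S(R(k,t),t)\big]=mJ=\pa_tJ,\qquad J(k,0)=1 .
\end{equation}

For a point $x$ in the quadrant, define $k(x,t)$ by $R(k,t)=|x|$. When $w$ is
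evaluated at $x$, it means $w(k(x,t),t)$. We also put
\[
 \sigma(x,t)=\frac{x_1}{\min(|x|,R(0,t))},\qquad
 \eta(\sigma)=\alpha\sigma^\alpha+\sigma^\gamma,\qquad \gamma=\frac1{500}.
\]
Regularity is measured at the scale of the distance to the axis:
\[
 [F]_x=\sup\Big\{|F(x')-F(x)|\Big(\frac{x_1}{|x'-x|}\Big)^{1/2}:\
 x_2'\ge0,\ 0<|x'-x|\le\frac{x_1}2\Big\}.
\]

Let $\delta=50\alpha$. We will propagate the following bounds:
\begin{itemize}
\item[(B1)] $y(k,t)\le\delta$ for all $k$.
\item[(B2)] Particles starting in $|x|\le\ell$ lie in
$\{\sigma\le2,\ |x|\le2\ell D_0\}$.
\item[(B3)] $|f(x)|\le4w\sigma^\alpha$ and $[f]_x\le C_1w\,\eta(\sigma)$.
\item[(B4)] $m\ge w/2$ for $k\ge1$.
\end{itemize}
Note that $f$ and $\na\rho$ are supported in the set in (B2). The constant $C_1$
is absolute and is fixed in Section \ref{S33}. Implicit constants may depend on
$\omega_0$ and $C_1$, but not on $\alpha$ or $A$. We choose $\alpha$ small, and
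then $A$ small depending on $\alpha$.

\subsection{Preliminary Calculations}
In this subsection we assume (B1)--(B4) on a time interval $(0,T]$.

For $k\ge0$, (B3) gives $|m|\le\frac8\pi w$. For all $k$ we have
$|m|\lesssim w$, so $J=e^{O(\delta)}$ by \eqref{J} and (B1). For $k<0$, the
support of $f$ meets the circle of radius $R(k)$ in an arc of angle
$O(R(0)/R(k))$ adjacent to the axis. Hence
$|m|\lesssim w\,(R(0)/R(k))^2\le we^k$. Since $D\to D_0$ as $k\to-\infty$, it
follows that
\begin{equation}\label{slow}
\begin{gathered}
 |\pa_k\log D|+|\pa_k\log w|+|\pa_k\log y|\lesssim\delta\quad\text{for all }k,\\
 D=D_0e^{O(\delta)},\qquad |S(R(k,t),t)-S_0(t)|\lesssim w(0,t)
 \quad\text{for }k\le1 .
\end{gathered}
\end{equation}

We first check that the outer flow is not disturbed. Since $S_0\ge4$, we have
$\int_0^tD_0\le D_0\le A^{-2}$. By (B4), $D(k,t)\ge D(1,t)\gtrsim1$ for
$k\ge1$, so $e^{k_+}\lesssim1/|x|$ for $|x|\le1$. Thus \eqref{slow} and (B2)
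give
\begin{equation}\label{tiny}
 w\lesssim A^{-1}|x|^{-C\delta},\qquad
 \operatorname{supp}f\subset\{|x|\le2A^{18}\},\qquad
 \|\omega^i\|_{L^4}\lesssim A^7 .
\end{equation}
By elliptic estimates, $|v|\lesssim A^7$ everywhere, and $|\na v|\lesssim A^2$
for $A^5\le|x|\le\frac14$. As $v_j$ vanishes on $x_j=0$, condition
\eqref{vsmall} holds for $|x|\ge2A^5$. While \eqref{vsmall} holds, Lemma
\ref{Louter} gives $d\gtrsim A^4$. By continuity the lemma applies on all of
$[0,T]$:
\begin{equation}\label{outer}
 S_0\approx e^{\kappa t},\qquad d\gtrsim A^4,\qquad
 e^{\kappa t}\lesssim\log(1/A).
\end{equation}
In particular,
\begin{equation}\label{ytop}
 w(k,t)\approx A\ell^\alpha D_0e^{-\kappa t},\qquad
 y(k,t)\approx A\ell^\alpha D_0e^{-2\kappa t}\qquad\text{for }k\le1,\ t\ge1 .
\end{equation}
So $w(0,t)\lesssim\delta S_0$ for $t\ge1$, while $w(0,t)\lesssim A$ for
$t\le1$. By \eqref{slow}, $S(R(k,t),t)\ge0$ for $k\le1$. By \eqref{J} and (B4),
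the same holds for $k\ge1$. Therefore $D$ and $P$ are nondecreasing in time.

The next lemma is the core of the argument.

\begin{lem}\label{Lmono}
For all $k\in\R$ and $0<s\le t\le T$,
\begin{equation}\label{mono}
 y(k,t)\le40\alpha,\qquad
 y(k,s)\lesssim y(k,t)\Big(\frac{D(k,s)}{D(k,t)}\Big)^{8\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Let $k\ge1$ and $Y=J-1$. By \eqref{J}, (B3) and (B4),
\begin{equation}\label{Y}
 \pa_k\log P=-\alpha+Y,\qquad \tfrac12w\le\pa_tY\le3w,\qquad Y(k,0)=0 .
\end{equation}
Since $y(t)=\int_0^t(t-s)P(s)\,ds$,
\[
 \pa_k\log y=-\alpha+\overline Y,\qquad
 \overline Y(t)=\frac1{y(t)}\int_0^t(t-s)P(s)Y(s)\,ds .
\]
Differentiating in $t$ and symmetrizing, we find
\[
 y^2\,\pa_t\overline Y=\iint_{0<s<s'<t}P(s)P(s')(s'-s)
 \big(Y(s')-Y(s)\big)\,ds\,ds' .
\]
By \eqref{Y}, $Y(s')-Y(s)\ge\frac12(y(s')-y(s))$. Also $Py\le(y^2/2)''$, so
\[
 \int_0^{s'}P(s)(s'-s)\big(y(s')-y(s)\big)\,ds\ge\tfrac12y(s')^2 .
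\]
Hence $y^2\pa_t\overline Y\ge\frac14\int_0^tPy^2$. Because $P$ is nondecreasing,
$w^2\le2Py$, and so $(wy^2)'=Py^2+2w^2y\le5Py^2$. We conclude that
\begin{equation}\label{key}
 \pa_t\pa_k\log y=\pa_t\overline Y\ge\frac w{20}
 \ge\frac1{60}\,\pa_t\pa_k\log D .
\end{equation}

Integration in time gives $\pa_k\log y\ge-\alpha+y/20$. If $y>20\alpha$ at some
$k\ge1$, then $y$ is unbounded as $k\to\infty$, contrary to (B1). So
$y\le20\alpha$ for $k\ge1$. For $k\le1$, \eqref{slow} gives
$y(k,t)\le2y(1,t)$. This proves the first bound.

For $k\le1$ the second bound holds even with the exponent $\frac12$. Indeed, it
is trivial for $t\le1$. For $t\ge1$ it follows from \eqref{ytop} and the
inequality $e^{2\kappa(t-s)}\le(D_0(t)/D_0(s))^{1/2}$. Since
$8\gamma\le\frac1{60}$, \eqref{key} shows that
\[
 \log\frac{y(k,t)}{y(k,s)}-8\gamma\log\frac{D(k,t)}{D(k,s)}
\]
is nondecreasing in $k\ge1$. This extends the bound to all $k$.
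\end{proof}

Next we estimate the velocity. A direct Schauder estimate would lose a factor
$1/\alpha$, because $f$ is only $C^\alpha$ across the axis. The loss is avoided
by comparison with a shear flow.

\begin{lem}\label{Lvel}
For $x$ in the quadrant with $|x|\le A^{15}$,
\begin{equation}\label{vel}
\begin{gathered}
 \na u=S(|x|,t)\HH+O(w+A),\qquad
 \frac{u_j}{x_j}=(-1)^jS(|x|,t)+O(w+A),\\
 [\na u]_x\lesssim w\,\eta(\sigma)+A .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Extend $f$ oddly in both variables, and let $U=\na^\perp Nf$ and $r=|x|$. We
first show that
\begin{equation}\label{U}
 \na U=(S(r,t)-S_0)\HH+O(w),\qquad [\na U]_x\lesssim w\,\eta(\sigma).
\end{equation}
By \eqref{slow}, the value of $w$ at radius $r'$ is at most
$w\max(r/r',r'/r)^{1/4}$. Expanding the kernel at the origin, we see that the
vorticity in $|\xi|>4r$ contributes $(S-S_0)\HH+O(w)$ to $\na U$. All other
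vorticity at distance $\gtrsim r$ from $x$ contributes $O(w)$. The derivatives
of these contributions are $O(w/r)$, which gives $O(w\min(1,\sigma))$ in the
seminorm.

If $x_1\ge r/100$, then $\sigma\gtrsim1$, and the Schauder estimate up to the
wall, at scale $r$, completes the proof of \eqref{U}. Otherwise it remains to
consider the square $\mathcal Q$ with center $(0,x_2)$ and half-side $r/10$. Put
$f^\flat(\xi)=f(\xi_1,x_2)$. In the middle half of $\mathcal Q$, the function
$N(f^\flat\mathbf 1_{\mathcal Q})$ differs from a function of $\xi_1$ alone,
with second derivative $-f^\flat$, by a harmonic function of size $O(wr^2)$. So
by (B3), $f^\flat$ contributes only to the error terms in \eqref{U}.

Let $r_*=\min(r,R(0,t))$. Consider $\xi\in\mathcal Q$ at distance about $s$ from
$(0,x_2)$, where $s\le r_*$. Join $\xi$ to $(\xi_1,x_2)$ by moving horizontally
out to distance $s$ from the axis, then vertically, and then back. By (B3),
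\[
 |f-f^\flat|(\xi)\lesssim w\,\eta(s/r_*)\Big(1+\log_+\frac s{|\xi_1|}\Big).
\]
Thus the mean of $|f-f^\flat|$ over the disc of radius $s$ about $(0,x_2)$ is
$O(w\,\eta(s/r_*))$. For $s>r_*$ this mean is $O(wr_*/s)$, by (B2). Near $x$,
at scale $x_1$, the function $f-f^\flat$ has $C^{1/2}$ norm $O(w\,\eta(\sigma))$
after rescaling. Now sum over dyadic $s\ge x_1$. We have
\[
 \sum_{x_1\le s\le r_*}\eta(s/r_*)+\sum_{s>r_*}\frac{r_*}s\lesssim1,\qquad
 \sum_{x_1\le s\le r_*}\frac{x_1}s\,\eta(s/r_*)
 +\sum_{s>\max(r_*,x_1)}\frac{x_1r_*}{s^2}\lesssim\eta(\sigma).
\]
The first sum is bounded uniformly in $\alpha$ thanks to the factor $\alpha$ in
$\eta$. These two sums bound the contributions of $f-f^\flat$ to $\na U$ and to
$[\na U]_x$. This proves \eqref{U}.

By \eqref{phi}, \eqref{flat} and \eqref{tiny}, both the size and the seminorm of
$\na v-\na U$ are $O(A^{-1}|x|^{3/4}+A^7)=O(A)$. The stream function of
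$\omega^o$ solves a homogeneous elliptic equation in $|x|<d$, so
$|\na^2u[\omega^o]|\lesssim d^{-2}\lesssim A^{-8}$ for $|x|\le2A^{15}$. By
symmetry, $\na u[\omega^o](0)=S_0\HH$. This gives the estimates for $\na u$.

Finally, $u_j/x_j$ is the average of $\pa_ju_j$ over the segment from $x$ to the
line $x_j=0$. By \eqref{J} and \eqref{slow},
\begin{equation}\label{Sdiff}
 |S(re^z,t)-S(r,t)|\lesssim w\,|z|e^{C\delta|z|},
\end{equation}
and averaging gives the remaining estimate.
\end{proof}

We now follow a particle backward in time. It may have crossed many scales on
its way up along the axis. Lemma \ref{Lmono} shows that it crossed them when
their vorticity was still weak.

\begin{lem}\label{Lpart}
Let $t\le T$, $|x|\le3\ell D_0(t)$ and $k=k(x,t)$. Let $X(s)$ be the trajectory
with $X(t)=x$, and put $Q(s)=D(k,t)/D(k,s)\ge1$. Then for $0\le s\le t$,
\begin{equation}\label{traj}
 X_1(s)=x_1Q(s)e^{O(\delta)},\qquad X_2(s)=x_2Q(s)^{-1}e^{O(\delta)},
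\end{equation}
\begin{equation}\label{Eint}
 \na u(X(s),s)=S(R(k,s),s)\HH+E(s),\qquad \int_0^t|E|\,ds\lesssim\delta .
\end{equation}
If $\sigma=\sigma(x,t)\le3$, then also
\begin{equation}\label{Hint}
 \int_0^t[\na u(s)]_{X(s)}\,ds\lesssim\delta(\alpha+\sigma^\gamma).
\end{equation}
\end{lem}

\begin{proof}
Split $[0,t]$ into the intervals on which $2^n\le Q<2^{n+1}$. By \eqref{mono},
\begin{equation}\label{wQ}
 \int_0^tw(k,s)Q(s)^{4\gamma}\,ds
 \lesssim y(k,t)\sum_{n\ge0}2^{-4\gamma n}\lesssim\delta .
\end{equation}
Note that $R(k,s)=|x|Q(s)$. Let $z(s)=\log(|X(s)|/R(k,s))$, and consider the
maximal interval $[s_0,t]$ on which $-2\log Q-1\le z\le1$. There
$|X(s)|\le e|x|D(k,t)\le A^{15}$, so Lemma \ref{Lvel} applies.

By \eqref{slow} and \eqref{Sdiff}, replacing $S(|X(s)|,s)$ by $S(R(k,s),s)$ in
\eqref{vel} gives errors $O(w(k,s)Q^\gamma+A)$, provided $\delta$ is small. By
\eqref{wQ} and \eqref{outer}, their time integral is $O(\delta)$. This proves
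\eqref{traj} and \eqref{Eint} on $[s_0,t]$. In turn, \eqref{traj} gives
$-2\log Q-C\delta\le z\le C\delta$, so $s_0=0$.

Let $\sigma\le3$. By \eqref{traj} and \eqref{slow}, we have
$\sigma(X(s),s)\lesssim\min(1,Q^2\sigma)$. Thus
\[
 [\na u(s)]_{X(s)}\lesssim w(k,s)Q^\gamma(\alpha+Q^{2\gamma}\sigma^\gamma)+A .
\]
Now \eqref{Hint} follows from \eqref{wQ}, since $At\le\delta\alpha$ for small
$A$.
\end{proof}

\subsection{Finite time blow up}\label{S33}

\begin{lem}\label{Lboot}
For a suitable absolute constant $C_1$, the bounds {\rm(B1)--(B4)} hold on
$(0,T_1)$.
\end{lem}

\begin{proof}
\emph{Improvement.} Assume the bounds on $(0,T]$. Lemma \ref{Lmono} improves
(B1). Take $x$ as in Lemma \ref{Lpart}, and let $a=X(0)$ be its label. By
\eqref{traj} and \eqref{slow},
\begin{equation}\label{label}
 a_1=\sigma\,\ell e^{-k_+}e^{O(\delta)},\qquad |a|\le\ell e^{-k}e^{O(\delta)} .
\end{equation}
For $k\ge0$ we have $\sigma\le1$ and $|x|\le\ell$. For $k<0$ and $|a|\le\ell$,
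\eqref{label} and \eqref{traj} give $\sigma\le e^{C\delta}$ and
$|x|\le\ell D_0e^{C\delta}$. This improves (B2).

By \eqref{Eint}, the vector $p(s)=\na\rho(X(s),s)/D(k,s)$ satisfies
\[
 p'=\operatorname{diag}\big(0,-2S(R(k,s),s)\big)p-E^Tp .
\]
Since $S\ge0$, we get
\begin{equation}\label{gradrho}
 |p|\le e^{C\delta}|\na\rho_0(a)|,\qquad
 p_1=\pa_1\rho_0(a)+O(\delta|\na\rho_0(a)|).
\end{equation}
Now $f(x,t)=h^{3/2}\int_0^tg\,p_1D(k,s)\,ds$, and $g,h=1+O(A)$ along the
trajectory. By \eqref{label},
\[
 Aa_1^\alpha\int_0^tD(k,s)\,ds=w\sigma^\alpha e^{O(\delta)} .
\]
So \eqref{databd} gives $|f|\le(3+C\delta)w\sigma^\alpha$. If $k\ge1$, then
$|a|<\ell/2$ and $\pa_1\rho_0(a)=Aa_1^\alpha$. Hence
\begin{equation}\label{fw}
 f=(1+O(\delta))\,w\sigma^\alpha,\qquad
 m=\Big(\frac2\pi+O(\delta)\Big)w\qquad\text{for }k\ge1 .
\end{equation}
This improves (B4) and the first half of (B3).

For the second half, let $|x'-x|=\lambda x_1$ with $\lambda\le\frac18$. We may
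assume that $x$ or $x'$ lies in the set in (B2). Then Lemma \ref{Lpart} applies
to each point of the segment from $x$ to $x'$, and the corresponding functions
$Q$ agree up to a factor $e^{O(\delta)}$. By \eqref{Eint} and \eqref{traj}, the
two trajectories satisfy
\[
 |X'(s)-X(s)|\le e^{C\delta}Q(s)|x'-x|\le2\lambda X_1(s).
\]
Subtract the equations for $\na\rho$ along $X$ and $X'$, and use \eqref{databd},
\eqref{Hint} and \eqref{gradrho}. This gives
\[
 |\na\rho(X'(s),s)-\na\rho(X(s),s)|
 \le C_2\,Aa_1^\alpha D(k,s)\,\lambda^{1/2}
 \big(\alpha+\sigma+C\delta(\alpha+\sigma^\gamma)\big).
\]
Here $C_2$ is absolute once $\delta$ is small; only $C$ depends on $C_1$. The
factors $g$ and $h$ vary by $O(\lambda\sigma)$ between the two trajectories.
Integrate in time, and treat $\frac18<\lambda\le\frac12$ by a bounded number of
steps. We obtain
\[
 [f]_x\le C_3(1+C\delta)\,w\,\eta(\sigma)
\]
with $C_3$ absolute. Choosing $C_1=4C_3$, and then $\alpha$ small, improves
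(B3).

\emph{Continuity.} It remains to check that the bounds hold for small $t$, and
that the quantities in them vary continuously. Fix a compact interval in
$[0,T_*)$. In this paragraph constants may depend on the solution. On the
support of $\omega^i$ we claim that
\[
 [\omega^i]_x+[\na\rho]_x+[\na u]_x\lesssim x_1^\alpha .
\]
Replace the modulus $\lambda^{1/2}$ in the seminorm by
$\lambda^{1/2}+\nu\lambda^\alpha$, and let $\mathcal N_\nu(t)$ be the supremum
of $x_1^{-\alpha}([\omega^i]_x+[\na\rho]_x)$. It is finite for $\nu>0$, since
the solution is $C^{1,\alpha}$. The function $\omega^o$ is Lipschitz, so the
Schauder estimate at scale $x_1$ gives
$[\na u]_x\lesssim x_1^\alpha(1+\mathcal N_\nu)$, uniformly in $\nu$. The flow is
bi-Lipschitz and preserves the axis. Thus
$\mathcal N_\nu(t)\lesssim1+\int_0^t\mathcal N_\nu$. Gronwall's inequality and
the limit $\nu\to0$ prove the claim.

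By symmetry we also have $|\na\rho|\lesssim x_1^\alpha$. So $f$, composed with
the flow, is Lipschitz in time in the norm
$\sup x_1^{-\alpha}(|F|+[F]_x)$. On its support, $w\sigma^\alpha$ and
$w\,\eta(\sigma)$ are bounded below by a multiple of $tx_1^\alpha$. Moreover
$\log D$ is Lipschitz in time, uniformly in $k$. This gives the continuity. It
also gives $f=t\,\pa_1\rho_0\,h^{3/2}g+O(t^2)$ in Lagrangian variables, in the
same norm. Hence (B1)--(B4) hold strictly for small $t$, by \eqref{databd}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The lower bound is Theorem \ref{T1}. For the upper bound take the data
\eqref{data}, with $A$ a small fixed multiple of $\ep$. By Lemma \ref{Lboot},
\eqref{ytop} and \eqref{outer}, for $1\le t<T_1$ we have
\[
 D_0(t)\lesssim\delta A^{-1}\ell^{-\alpha}e^{2\kappa t}
 \lesssim A^{-1-20\alpha}\log^2(1/A).
\]
For small $\alpha$ and $A$ this is less than $\frac12A^{-2}$. So $D_0$ never
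reaches the value $A^{-2}$, and $T_1=T_*$. Now \eqref{outer} gives
$e^{\kappa T_*}\lesssim\log(1/A)$, that is,
\[
 T_*\le\frac\pi2\log\log\frac1\ep+C .
\]

Finally we show that the vorticity blows up on the wall. Suppose that
$w(k,t)\le M$ for all $k\ge1$ and $t<T_*$. Choose $s<T_*$ with
$M(T_*-s)\le\alpha/12$. Since $D(\cdot,s)$ is bounded, there is $k_1\ge1$ such
that $y(k,s)\le\alpha/12$ for $k\ge k_1$. Then $y(k,t)\le\alpha/6$ for
$k\ge k_1$ and all $t<T_*$. By \eqref{Y}, $\pa_k\log P\le-\alpha/2$ for
$k\ge k_1$. Together with \eqref{slow}, this shows that $P$ is bounded on
$\R\times[0,T_*)$. By \eqref{gradrho} and \eqref{label}, so is
$\|\na\rho\|_\infty$. The solution then continues past $T_*$, a contradiction.

Since $w$ is increasing in time, $\sup_{k\ge1}w(k,t)\to\infty$ as $t\to T_*$. On
the wall $\sigma=1$ for $k\ge1$, and \eqref{fw} gives
$\omega=(1+O(\delta))w$ there. This completes the proof.
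\end{proof}

\end{document}
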